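# A complete system of relations for multiple polylogarithms at roots of unity of order $2^n$ and $2\cdot 3^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $N=4,8,16,\dots$ and $N=6,18,54,\dots$ we give finitely many explicit equations for the generating series of cyclotomic multiple zeta values of level $N$. We prove that they imply every motivic relation in every weight. This determines all "non-standard" relations at these levels, gives defining equations for the motivic Galois group of $\mathbb Z[\mu_N,1/N]$, and proves the Deligne–Goncharov dimension bound without $K$-theory. We also prove Broadhurst's odd-weight sum rule for multiple Deligne values.

## 1. Introduction

For $a_i\in\{0\}\cup\mu_N$ put
$$G(a_1,\dots,a_w)=\int_{1>t_1>\dots>t_w>0}\ \prod_{i=1}^w\frac{dt_i}{t_i-a_i},$$
shuffle-regularized by $G(0)=G(1)=0$. The *weight* is $w$, and the *depth* is the number of nonzero $a_i$. These numbers span the cyclotomic multiple zeta values of level $N$.

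They have lifts $G^{\mathfrak m}$ to the graded ring $\mathcal P_N$ of effective motivic periods of mixed Tate motives over $\mathbb Z[\mu_N,1/N]$. Grothendieck's period conjecture predicts that all relations among the numbers already hold in $\mathcal P_N$. Deligne and Goncharov [DG] computed the size of $\mathcal P_N$ from algebraic $K$-theory. This shows that many relations exist, but does not say what they are.

### Previous results

- **Levels 1 and 2.** Complete systems are known. Level 2 is due to Hirose and Sato [HS], see also [H1]. Level 1 follows from Brown's theorem [Br] and the recent proof of the Deligne–Drinfeld conjecture [O, W], see also [H3].
- **Higher levels.** Zhao [Z] found that the standard relations, which come from double shuffle and distribution, are insufficient already for $N=4$ in weight 3. Au [A] found further relations and reached the motivic bound by computer up to weights $6,5,4$ for $N=4,6,8$ respectively.
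- **Multiple Clausen values.** These are the level-6 values with $a_i\in\{0,e^{-\pi i/3}\}$. Sun and Zhou [SZ] proved reductions for them up to weight 8. They point out the lack of provable level-6 tables beyond weight 5.
- **Bases.** Bases of $\mathcal P_N$ made of cyclotomic values are known for $N=2,3,4,8$ (Deligne [D2]) and for all powers of 2 or 3 (Hirose [H2]). Deligne's theorem at level 6 concerns the unramified subring.
- **Number fields.** Kupers, Rudenko and Sierra [KRS] presented the motivic Lie coalgebra of any number field. Their presentation works modulo products and $\pi i$, and uses arbitrary points of the field. It does not give a finite closed system at a fixed level.

To my knowledge, no such system was known to be complete in all weights at any level $N>2$.

### Results

Throughout,
$$N=2p^n,\quad p\in\{2,3\},\quad n\ge1,\qquad \zeta=e^{2\pi i/N},\qquad K=\mu_{p^{n-1}},\qquad \beta=\zeta^{p-1}.$$
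In §2 we define a graded $\mathbb Q$-algebra $\mathcal Z_N$. Its generators are symbols for $\pi i$ and the level-$N$ values. Its relations are the shuffle, octagon and distribution equations, together with finitely many pentagon equations.

A *standard word* is a concatenation of blocks of the following kinds:

- $(0^m,\varepsilon)$ with $m\geq0$ and $\varepsilon\in\beta K$;
- if $p=3$, a single letter $\star$, standing for the sum of the letters $\varepsilon\in-K$.

For $N=6$ the blocks are $(0^m,e^{2\pi i/3})$ and $(-1)$.

**Theorem A.** *The natural map $\mathcal Z_N\to\mathcal P_N$ is an isomorphism. The elements $(\pi i)^jG^{\mathfrak m}(\mathbf a)$, with $j\ge0$ and $\mathbf a$ standard, form a basis. The Hilbert series is*
$$H(t)=\frac1{1-(p^{n-1}+p-1)t+(p-2)t^2}.$$

The theorem has the following consequences.

1. Every motivic relation at any level dividing $N$ follows from the equations of §2. In each weight, Gaussian elimination reduces every value to the basis, with no numerical input. This covers all multiple Clausen values and the deformed Apéry-like series of [SZ]. For level $3^n$ the derivations pass through level $2\cdot3^n$.
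2. With $\pi i$ set to zero, the equations define the prounipotent motivic Galois group of $\mathbb Z[\mu_N,1/N]$.
3. The Deligne–Goncharov bound for the complex numbers of level $N$ has an elementary proof, contained in §§2–4.
4. Cyclotomic values of level $2\cdot3^n$ span $\mathcal P_{2\cdot 3^n}$. This extends [H2]. For $p=2$ the basis is Hirose's, and the new statement is the completeness of the relations.

Our second result is Conjecture 4 of Broadhurst [B], which he placed "at the heart" of his paper. Sun and Zhou proved the existence part for $w\le7$ and asked about all weights. Broadhurst's Conjecture 5 was recently proved in [GD].

**Theorem B.** *Let $w\geq3$ be odd and $\rho=e^{\pi i/3}$. There are integers $C_0,C_2,\dots,C_{w-3}$, all nonzero, such that*
$$\sum_a C_a\operatorname{Im}G(0^a,\rho,0^{w-2-a},1)\in\mathbb Q\,\pi^w .$$
*Up to scaling, this is the only combination whose motivic lift reduces to products and values of depth one.*

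Completeness in Theorem A and uniqueness in Theorem B are motivic statements. For the complex numbers they would follow from the period conjecture.

### Method

We move the singularities along monomials $\varepsilon z^{-k}$. This gives confluence relations in the sense of [HS]. We then linearize and reduce modulo $p$, an idea used in [D2, HS, H2, O].

The new step is to choose the exponents $k$ congruent modulo $p$, so that collisions between moving points contribute only very simple derivations. For $p=2$ these derivations drop out. For $p=3$ we remove them by shifting the letters by an infinitesimal full twist.

## 2. The equations

We use noncommuting letters $e_0$ and $e_\varepsilon$ ($\varepsilon\in\mu_N$), and put $e_\infty=-e_0-\sum e_\varepsilon$. Define two automorphisms, $f\mapsto f^*$ and $r$, by
$$*:\ e_0\mapsto e_\infty,\ \ e_\varepsilon\mapsto e_{1/\varepsilon};\qquad\qquad r:\ e_0\mapsto e_0,\ \ e_\varepsilon\mapsto e_{\zeta\varepsilon}.$$
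For $A\subset\mu_N$, let $f|_A$ be the result of setting $e_\varepsilon=0$ for $\varepsilon\in\mu_N\setminus A$.

Let $S$ be a set of functions $\varepsilon z^{-k}$ with $\varepsilon\in\mu_N$ and $k\ge-1$. Call $S$ *admissible* if

- $\varepsilon\ne1$ whenever $k\neq0$, and
- for distinct $a,b\in S\cup\{1\}$, all nonzero roots of $a-b$ lie in $\mu_N$.

There are finitely many admissible sets.

Let $\mathcal A_S$ be the algebra of noncommutative series in letters $e_a$, $a\in S\cup\{0\}$. In $\mathcal A_S$, a letter indexed by any other function means zero. For $c\in\{0\}\cup\mu_N$ put $v_c(a,b)=\operatorname{ord}_{z=c}(a-b)$ and $v_c(a,a)=0$. Define operators on $\mathcal A_S$ by
$$\nabla_c(e_{a_1}\cdots e_{a_m})=\sum_{j=0}^m\ \sum_{b\in S\cup\{0\}}\big(v_c(a_j,b)-v_c(a_{j+1},b)\big)\,e_{a_1}\cdots e_{a_j}\,e_b\,e_{a_{j+1}}\cdots e_{a_m},$$
where $a_0=1$ and $a_{m+1}=0$. Write $f(\nabla)$ for the substitution $e_c\mapsto\nabla_c$. We also need three substitutions with values in $\mathcal A_S$:

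| | image of $e_0$ | image of $e_\varepsilon$ |
|---|---|---|
| $Y$ | $e_0$ | $\sum_k e_{\varepsilon z^{-k}}$ |
| $Y^0$ | $e_0+\sum_\xi e_{\xi z}$ | $e_\varepsilon$ |
| $Y^-$ | $e_0$ | $e_{\varepsilon z}$ |

Let $\varpi$ be a symbol of weight one. Let $\Phi=1+\sum Z(a_1,\dots,a_w)e_{a_1}\cdots e_{a_w}$ have indeterminate coefficients, graded by $w$.

**Definition.** $\mathcal Z_N$ is the quotient of $\mathbb Q[\varpi,Z(\cdots)]$ by the coefficients of the following homogeneous equations.

**(S)** $\Phi$ is group-like, and $Z(0)=Z(1)=0$.

**(O)** With $C_\pm=(\Phi^*)^{-1}e^{\mp\varpi e_1}\Phi$,
$$C_+=e^{2\varpi e_\infty/N}\;r(C_-)\;e^{2\varpi e_0/N}.$$

**(D)** For each prime $q\mid N$, with $\ell_q=\sum_{\xi^q=1}Z(\xi)$,
$$\Phi(e_0\mapsto qe_0,\ e_\varepsilon\mapsto e_{\varepsilon^q})=e^{\ell_qe_1}\,\Phi|_{\mu_{N/q}}.$$

**(P)** For each admissible $S$,
$$\Phi(Y)=\Phi(\nabla)\Big(\Phi(Y^0)\,\Phi^*(Y^-)^{-1}\,\Phi(Y^-)\Big).$$

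The proof of Theorem A uses only three sets $S$ for $p=2$, and five for $p=3$.

**Proposition 2.1.** *The equations hold for $(\varpi,Z)=(\pi i,G)$, and for the motivic lifts.*

*Proof.* Let $F$ solve $dF=\sum_a e_a\,d\log(t-a)\,F$ with $F\sim t^{e_0}$ at $0$. Then $F\sim(1-t)^{e_1}\Phi$ at $1$. Equation (S) is standard. Equation (D) follows by pulling back the level-$N/q$ solution along $t\mapsto t^q$.

The series $C_+$ and $C_-$ are the holonomies from $0$ to $\infty$ along the positive axis, passing above and below $1$ respectively. Equation (O) says that the two sides of the sector $0<\arg t<2\pi/N$ are homotopic.

For (P), let $F(z,t)\in\mathcal A_S$ be the generating series of the regularized iterated integrals from $0$ to $t$ with singularities $a(z)$. We use the standard differential formula
$$dG(a_1,\dots,a_m;t)=\sum_jG(\dots,\widehat{a_j},\dots;t)\,\big(d\log(a_{j-1}-a_j)-d\log(a_{j+1}-a_j)\big),$$
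where $a_0=t$, $a_{m+1}=0$ and $d\log0=0$ (see [SZ, (3.1)]). It gives $dF=\omega F$ with
$$\omega=\sum_be_b\,d\log(t-b)+\sum_c\Big(\nabla_c-\sum_bv_c(1,b)e_b\Big)d\log(z-c).$$
Here letters act by left multiplication. The connection is flat, because $(\omega\wedge\omega)F=0$ and the coefficients of $F$ are linearly independent over the rational functions.

Blow up the origin of the $(z,t)$-plane. The square $0<z,t<1$ becomes a pentagon with normal crossings at its corners. By the first admissibility condition, no other pole of $\omega$ meets its closure. Restricting $\omega$ to the five sides gives these regularized holonomies.

- Along $t=0$, the holonomy fixes the vector $1\in\mathcal A_S$.
- Along $z=1$, it is $\Phi(Y)$.
- Along the exceptional divisor, where $t/z$ runs from $0$ to $\infty$, it is $\Phi^*(Y^-)^{-1}\Phi(Y^-)$.
- Along $z=0$, it is $\Phi(Y^0)$.
- Along $t=1$, it is $\Phi(\nabla)$.

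The path along the first two sides is homotopic to the path along the last three. Applying both holonomies to $1$ gives (P).

These arguments use only composition and homotopy of paths, morphisms over $\mathbb Q(\mu_N)$, and restriction to boundary divisors at tangential base points. These operations are compatible with the realizations of unipotent fundamental groupoids [D1]. So the equations hold in the period ring of the category of realizations. The ring $\mathcal P_N$ embeds in that ring, because the realization functor is fully faithful with image stable under subobjects [DG, 2.14]. This is the usual argument for the motivic pentagon. The motivicity of general confluence relations is also proved in [HS, Part 2]. ∎

## 3. Degenerating the equations

### 3.1 Linearization

Fix $w\ge2$. Linear forms on the weight-$w$ indecomposables of $\mathcal Z_N$ correspond to solutions $\Phi=1+\eta\psi$, $\varpi=0$ over $\mathbb Q[\eta]/(\eta^2)$, with $\psi$ of weight $w$. Such a $\psi$ is a Lie polynomial. With $\Omega=\psi-\psi^*$, it satisfies
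$$
\begin{gathered}
r\Omega=\Omega,\qquad \psi|_{\mu_{N/p}}=\psi(e_0\mapsto pe_0,\ e_\varepsilon\mapsto e_{\varepsilon^p}),\\
\psi(Y)=\psi(\nabla)1+\psi(Y^0)+\Omega(Y^-).
\end{gathered}\tag{3.1}
$$

The dimension of the solution space of a finite linear system cannot decrease when we pass to the associated graded system of a filtration. Nor can it decrease when we reduce an integral system modulo $p$. We apply three such operations to (3.1).

### 3.2 The depth filtration

Let $V=\mathbb Z[\mu_N][x]$, with basis $\langle\varepsilon\rangle x^m$. It is a Hopf algebra in which $\langle\varepsilon\rangle$ is group-like and $x$ is primitive. Write $\Delta v=\sum v'\otimes v''$. For $k\in\mathbb Z$, let $[k]$ be the endomorphism $\langle\varepsilon\rangle\mapsto\langle\varepsilon^k\rangle$, $x\mapsto kx$. Put
$$e(\langle\varepsilon\rangle x^m)=\operatorname{ad}(e_0)^me_\varepsilon,\qquad y_k(\langle\varepsilon\rangle x^m)=\operatorname{ad}(e_0)^me_{\varepsilon z^{-k}}\in\mathcal A_S .$$
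By Lazard elimination, $\psi$ lies in the free Lie algebra on $e(V)$.

Filter by depth, the number of letters other than $e_0$, and keep the lowest-order part of each map in (3.1). Then $*$ becomes $[-1]$, $r$ becomes multiplication by $\langle\zeta\rangle$, and the distribution substitution becomes $[p]$. The substitutions $Y,Y^0,Y^-$ send $e(v)$ to $\sum_ky_k(v)$, $y_0(v)$, $y_{-1}(v)$ respectively.

**Lemma 3.1.** *To lowest order, the substitution $\nabla$ sends $e(h)$ to the operator*
$$\nabla(h)=\sum_{k\ne0}y_k([k]h)+\delta(h).$$
*The first term acts by left multiplication, and $\delta(h)$ is the derivation*
$$\delta(h)\,y_k(v)=\sum_{l\ne k}\sum\big[y_k(v'),\ y_l(v''\cdot[l-k]h)\big].$$

*Proof.* Let $\xi\in\mu_N$. For $k\neq l$, the functions $\varepsilon z^{-k}$ and $\varepsilon'z^{-l}$ agree at $z=\xi$ exactly when $\varepsilon'=\varepsilon\xi^{l-k}$, and the zero is simple. The derivation part of $\nabla_\xi$ kills $e_0$. This gives the formula for $h=\langle\xi\rangle$.

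The depth-preserving part of $\nabla_0$ is the derivation $M$ with $My_k(v)=k\,y_k(xv)$. Since $\Delta(xv)=\sum (xv'\otimes v''+v'\otimes xv'')$, the formulas give $[M,\nabla(h)]=\nabla(xh)$. Induct on the power of $x$. ∎

### 3.3 Reduction modulo $p$

Now reduce modulo $p$. Let $\kappa$ generate the $p$-group $K$, and put $u=\langle\kappa\rangle-1$. Filter $V/pV$, and the free algebras built from it, by powers of $u$.

Call $j\bmod 2p$ the *class* of $\zeta^j$. The classes form the group $C=\mu_N/K=\mathbb Z/2p$, and
$$\operatorname{gr}(V/pV)=\mathbb F_p[C]\otimes R,\qquad R=\mathbb F_p[x,u]/(u^{|K|}).$$
In $R$, both $x$ and $u$ are primitive, and $[k]$ multiplies both by $k$. In particular $[p]$ is the augmentation of $R$.

We use only sets $S$ given by a *pattern* $\Sigma\subset C\times\mathbb Z_{\geq-1}$. This means that $S$ consists of all $\varepsilon z^{-k}$ with $(\text{class of }\varepsilon,\,k)\in\Sigma$. Such a set is admissible if the following hold.

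- Class $0$ occurs only with $k=0$.
- For $(d,k),(d',l)\in\Sigma\cup\{(0,0)\}$ with $k<l$, we have $l-k\mid 2p$ and $d'-d\in(l-k)C$.

Every pattern below satisfies these conditions. For such $S$, all the maps in §3.2 respect the $u$-filtration, so we may pass to the associated graded system.

We write the result with generating series. Let $s=\sum r_i\otimes r_i^\vee$ be the canonical element of $R\,\widehat\otimes\,R^\vee$. It is group-like over the commutative ring $R^\vee$. A linear map $f$ on $R$ is recorded by the series $f(s)$. Products of series correspond to convolution, $f\circ[k]$ is recorded by $f(s^k)$, and
$$s^p=1 .$$
Let $t$ be an independent copy of $s$.

The unknown $\psi$ is now a Lie polynomial of weight $w$ in the coefficients of series $E_c(s)$, $c\in C$. The generator $E_c(x^mu^j)$ has weight $m+1$. For $A\subset C$, let $\psi|_A$ be the result of setting $E_c=0$ for $c\notin A$. Put
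$$\psi^*=\psi\big(E_c(s)\mapsto E_{-c}(s^{-1})\big),\qquad \Omega=\psi-\psi^* .$$
The degenerate system is as follows.

**(o)** $\Omega$ is invariant under $E_c\mapsto E_{c+1}$.

**(d)** $\psi|_{\{0,p\}}=\psi\big(E_c(s)\mapsto E_{pc}(1)\big)$.

**(p)** For each pattern $\Sigma$,
$$\psi\Big(E_c\mapsto\sum_ky_{c,k}\Big)=\psi(E_c\mapsto\bar\nabla_c)\,1+\psi(E_c\mapsto y_{c,0})+\Omega(E_c\mapsto y_{c,-1}).$$

Equation (p) holds in the free algebra on the coefficients of the series $y_{c,k}(s)$, where $y_{c,k}=0$ for $(c,k)\notin\Sigma$. The operators are
$$\bar\nabla_c(s)=\sum_{k\ne0}y_{kc,k}(s^k)+\delta_c(s),\qquad \delta_c(s)\,y_{d,k}(t)=\sum_{l\ne k}\big[y_{d,k}(t),\ y_{d+(l-k)c,\,l}(ts^{l-k})\big].\tag{3.2}$$

## 4. The upper bound

Let $\psi$ be a solution of (o), (d), (p) of weight $w\geq2$.

Call $c\in C$ a *collision class* of $\Sigma$ if $(l-k)c=d'-d$ for some $(d,k),(d',l)\in\Sigma\cup\{(0,0)\}$ with $k\ne l$. By (3.2), $\bar\nabla_c=0$ for all other $c$. So the first term on the right of (p) depends only on the restriction of $\psi$ to the collision classes.

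**Lemma 4.1.** *We have $\psi|_{\{0,p\}}=0$, and $\Omega|_{\{c,c+p\}}=0$ for every $c$.*

*Proof.* By (d), each of $\psi|_{\{0\}}$ and $\psi|_{\{p\}}$ is a Lie polynomial in a single generator of weight one. Both vanish, since $w\ge2$.

The pattern $\{(0,0),(p,1)\}$ has $p$ as its only collision class. So (p) gives $\psi|_{\{0,p\}}=0$. Hence $\Omega|_{\{0,p\}}=0$, and (o) gives the other cosets. ∎

In every pattern below, the classes with $k=-1$ lie in a single coset $\{c,c+p\}$. So the last term of (p) always vanishes.

**Lemma 4.2.** *If the restrictions of $\psi$ to the even classes and to the odd classes both vanish, then $\psi=0$.*

*Proof.* Use the pattern with $k=0$ on the even classes and $k=1$ on the odd classes. Its collision classes are odd, so the right side of (p) vanishes. The left side is $\psi$ with its letters renamed. ∎

### 4.1 The case $p=2$

**Proposition 4.3.** *If $p=2$ and $\psi|_{\{1\}}=0$, then $\psi=0$.*

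*Proof.* Take $\Sigma=\{(1,1),(3,-1)\}$, and write $a=y_{1,1}$, $b=y_{3,-1}$. Since $s^2=1$, formula (3.2) gives
$$\bar\nabla_1(s)=a(s)+b(s)+\tau,\qquad\bar\nabla_3(s)=\tau,\qquad\bar\nabla_0=\bar\nabla_2=0 .$$
Here $\tau$ is the derivation with $\tau a(t)=[a(t),b(t)]=-\tau b(t)$. It vanishes on the algebra generated by the coefficients of $a+b$. So (p) reads
$$\psi|_{\{1,3\}}(a,b)=\psi|_{\{1\}}(a+b)=0 .$$
Lemmas 4.1 and 4.2 finish the proof. ∎

### 4.2 The case $p=3$

Write $\psi|_{\{2,5\}}=\varphi(E_2,E_5)$.

**Lemma 4.4.** *If $\varphi=0$, then $\psi=0$.*

*Proof.* Consider the patterns
$$\{(4,-1),(0,0),(2,1)\}\qquad\text{and}\qquad\{(1,-1),(3,0),(5,1)\}.$$
Each has collision classes $2$ and $5$. By (p) and Lemma 4.1, they give $\psi|_{\{0,2,4\}}=0$ and $\psi|_{\{1,3,5\}}=0$. Apply Lemma 4.2. ∎

The next step replaces the whole family $E_5(s)$ by one generator of weight one. Let $\mathfrak a$ be the free Lie algebra on the coefficients of two series $A(s),B(s)$, extended by an element $\theta$ acting as the derivation
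$$[\theta,A(s)]=[A(s),B(s)],\qquad[\theta,B(s)]=[B(s),A(s)].$$

**Proposition 4.5.** *In $\mathfrak a$ we have $\varphi\big(A(s),B(s)\big)=\varphi\big(A(s),-A(s)-\theta\big)$.*

*Proof.* Take $\Sigma=\{(2,2),(2,-1),(5,-1)\}$, and write $a=y_{2,2}$, $a'=y_{2,-1}$, $b=y_{5,-1}$. Since $s^3=1$, formula (3.2) gives
$$
\begin{aligned}
\bar\nabla_4(s)&=(a+a')(s^{-1})+\tau', &\bar\nabla_0=\bar\nabla_2&=\tau',\\
\bar\nabla_1(s)&=(a+b)(s^{-1})+\tau, &\bar\nabla_3=\bar\nabla_5&=\tau .
\end{aligned}
$$
With all series taken at the same argument, the derivations are
$$\tau'a=[a,a']=-\tau'a',\quad\tau'b=0;\qquad\qquad \tau a=[a,b]=-\tau b,\quad \tau a'=0 .$$
Equation (p) reads
$$\varphi(a+a',b)=\psi(\bar\nabla)\,1.\tag{4.1}$$

Put $T(s)=A(s)+B(s)+\theta$. By the definition of $\theta$,
$$[T(s),A(s)]=[T(s),B(s)]=0 .$$
Define an algebra homomorphism $\chi$ into the enveloping algebra of $\mathfrak a$ by
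$$a\mapsto T,\qquad a'\mapsto A-T,\qquad b\mapsto B-T .$$
It kills $[a(s),a'(s)]$ and $[a(s),b(s)]$. By the Leibniz rule, $\chi\circ\tau=\chi\circ\tau'=0$. Therefore
$$\chi\circ\bar\nabla_4(s)=A(s^{-1})\,\chi,\qquad\chi\circ\bar\nabla_1(s)=B(s^{-1})\,\chi,$$
and $\chi\circ\bar\nabla_c=0$ for the other classes.

So $\chi$ sends the right side of (4.1) to $\psi^*|_{\{2,5\}}(A,B)$. This equals $\varphi(A,B)$, because $\Omega|_{\{2,5\}}=0$. It sends the left side to $\varphi(A,B-T)=\varphi(A,-A-\theta)$. ∎

### 4.3 Counting

Let $\mathfrak f$ be the free graded Lie algebra with $p^{n-1}$ generators in each positive weight, and one further generator of weight one if $p=3$. Its graded dimensions do not depend on the ground field.

**Proposition 4.6.** *The Hilbert series of $\mathcal Z_N$ is coefficientwise at most $H(t)$.*

*Proof.* First let $w\ge2$. We embed the solution space of (o), (d), (p) in $\mathfrak f_w$.

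For $p=2$ use $\psi\mapsto\psi|_{\{1\}}$, which is injective by Proposition 4.3. For $p=3$ send $\psi$ to $\varphi(A,-A-\theta)$, computed in the *free* Lie algebra on $\theta$ and the coefficients of $A$. If this vanishes, so does its image in $\mathfrak a$. Then $\varphi=0$ by Proposition 4.5, and $\psi=0$ by Lemma 4.4.

By §3, the weight-$w$ indecomposables of $\mathcal Z_N$ therefore have dimension at most $\dim\mathfrak f_w$.

In weight one, work modulo $\varpi$. Equation (O) says that $Z(\varepsilon)-Z(\varepsilon^{-1})$ is independent of $\varepsilon$. It is therefore zero. Equation (D) gives $Z(\varepsilon)=\sum_{\xi^q=\varepsilon}Z(\xi)$ for $\varepsilon\neq1$.

For $p=2$, repeated square roots express every $Z(\varepsilon)$ through classes $\pm1$. For $p=3$ and $\varepsilon\neq\pm1$, repeated cube roots lead to classes $\pm1,\pm2$. The relation $Z(\xi)=Z(\xi^2)-Z(-\xi)$ then removes classes $\pm1$.

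So weight one is spanned by $\varpi$, the $Z(\varepsilon)$ with $\varepsilon\in\beta K$, and, if $p=3$, $Z(-1)$. It has dimension at most $1+\dim\mathfrak f_1$.

By Poincaré–Birkhoff–Witt, the Hilbert series of $\mathcal Z_N$ is at most
$$\frac1{1-t}\cdot\frac1{1-p^{n-1}\frac t{1-t}-(p-2)t}=H(t).\qquad∎$$

Together with the analytic part of Proposition 2.1, this proves the Deligne–Goncharov bound at level $N$ without motives.

## 5. The lower bound

We use three facts from [DG]. See [G] for the language of motivic periods.

**(M1)** The graded Lie algebra $\mathfrak u$ of the prounipotent motivic Galois group $U$ is isomorphic to $\mathfrak f$. It acts on $\mathcal P_N$ by derivations, and an element of degree $m$ lowers weight by $m$. There is an equivariant graded isomorphism $\mathcal P_N\cong\mathcal O(U)\otimes\mathbb Q[\pi i]$. So $\mathcal P_N$ has Hilbert series $H(t)$. The count in degree one uses that exactly one prime of $\mathbb Q(\mu_N)$ lies above each prime dividing $N$.

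**(M2)** ([DG, §5].) Each $\sigma\in\mathfrak u$ of degree $m$ determines a Lie polynomial $f_\sigma$ of weight $m$ and depth at least one, with
$$\sigma\Phi^{\mathfrak m}=(f_\sigma+\partial_{f_\sigma})\Phi^{\mathfrak m}.$$
Here $\partial_f$ is the derivation with $\partial_fe_0=0$ and $\partial_fe_{\zeta^j}=[e_{\zeta^j},r^jf]$.

**(M3)** ([DG, Théorème 6.8].) The depth-one parts of the $f_\sigma$ are exactly the $e(h)$, $h\in V\otimes\mathbb Q$, with
$$[-1]h=h,\qquad h|_{\mu_{N/q}}=[q]h\quad\text{for all primes }q\mid N .$$
In weight one, the second condition is imposed only modulo $\langle1\rangle$, and the coefficient of $\langle1\rangle$ in $h$ is zero. The depth-one part determines the class of $\sigma$ in $\mathfrak u^{\rm ab}$.

Let $b=p-1$ be the class of $\beta$.

**Lemma 5.1.** *For each monomial $\nu=x^mu^j$ of $R$ there is $\sigma_\nu\in\mathfrak u$ of degree $m+1$ whose depth-one part is $p$-integral and has, modulo $p$, the $u$-adic leading form*
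$$E_b(\nu)+E_{-b}([-1]\nu).$$
*When $\nu=1$, an additional multiple of $E_0(1)$ is allowed. If $p=3$, there is also $\sigma_\star$ of degree one with $f_{\sigma_\star}=e_{-1}$, whose leading form is $E_3(1)$.*

*Proof.* Put $h_0=(1+[-1])\big(\langle\beta\rangle x^m(\langle\kappa\rangle-1)^j\big)$. It is supported outside $\mu_{N/p}$.

If $m\ge1$, then $[p]$ is divisible by $p$ in this weight. So $h_1=(1-[p])^{-1}h_0$ is $p$-integral and congruent to $h_0$.

If $m=0$, let $h_1=\sum[p^i]h_0$, summed over the $i\geq0$ with $\beta^{p^i}\ne1$. For $j\ge1$, the terms with $i\geq1$ have higher $u$-order, since $[p]u\equiv u^p$. For $j=0$, they contribute a multiple of $E_0(1)$ modulo $(p,u)$.

In all cases $h_1$ has the required leading form. It satisfies the conditions of (M3) for inversion and for $q=p$. This settles $p=2$.

For $p=3$, the element $h_1$ is supported on $\mu_{3^n}$, where $[2]$ is invertible over $\mathbb Z_{(3)}$. Put
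$$h=h_1+\langle-1\rangle\big([2]^{-1}h_1-h_1\big).$$
Then $[2]h=h_1=h|_{\mu_{N/2}}$, and the other conditions of (M3) persist. We have $[2]^{-1}h_1=[-2]^{-1}h_1$, and $[-2]$ acts trivially on $\operatorname{gr}\mathbb F_3[\mu_{3^n}][x]$. So the correction term has higher $u$-order.

Finally, $\langle-1\rangle$ satisfies (M3) when $p=3$. ∎

**Proposition 5.2.** *The $G^{\mathfrak m}(\mathbf a)$ with $\mathbf a$ standard are linearly independent modulo $\pi i\,\mathcal P_N$.*

*Proof.* Fix a weight $w$. Let $\sigma_1,\dots,\sigma_d$ be elements from Lemma 5.1 of total degree $w$, and put $f_i=f_{\sigma_i}$. The operator $\sigma_d\cdots\sigma_1$ is a linear form on the weight-$w$ part of $\mathcal P_N/(\pi i)$. By (M2), its value on $G^{\mathfrak m}(\mathbf a)$ is the coefficient of $\mathbf a$ in
$$(f_1+\partial_{f_1})\cdots(f_d+\partial_{f_d})\,1.\tag{5.1}$$

This expression has depth at least $d$. So the matrix pairing such sequences with standard words is block triangular by depth, with square diagonal blocks. We show that each diagonal block is invertible modulo $p$.

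The depth-$d$ part of (5.1) involves only the depth-one parts $e(h_i)$. For these,
$$\partial_{e(h)}e(v)=\sum[e(v'),e(v''h)].$$
Reduce modulo $p$ and pass to $u$-adic leading forms. Let $J$ be the ideal generated by the $E_c$ with $c\ne1$ if $p=2$, and with $c\notin\{2,3\}$ if $p=3$.

All the derivations that occur have image in $J$. To see this, note that the derivation attached to class $c'$ brackets a letter of class $c$ with one of class $c+c'$. Then:

- for $p=2$, adding $\pm1$ moves class $1$ out of $\{1\}$;
- for $p=3$, adding $\pm2$ or $3$ moves classes $2$ and $3$ out of $\{2,3\}$;
- the derivation attached to $E_0(1)$ sends $E_c(s)$ to $[E_c(s),E_c(s)]=0$.

Hence, modulo $J$, the leading form of (5.1) is the product of the corresponding generators $E_b(\nu_i)$ and $E_3(1)$.

Now consider the map that extracts standard coefficients. It discards words ending in $e_0$ and cuts the others into blocks $e_0^me_\varepsilon$. It keeps the blocks with $\varepsilon\in\beta K$, sends $e_\varepsilon$ with $\varepsilon\in-K$ to $\star$ if $p=3$, and kills all other blocks. This map respects the $u$-filtration, and its associated graded map kills $J$.

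Expand a product of elements $\operatorname{ad}(e_0)^{m_i}e_{\varepsilon_i}$ into blocks. The result is $\prod e_0^{m_i}e_{\varepsilon_i}$ plus terms with lexicographically smaller exponent sequences. So in the basis $\langle\beta\rangle u^j$ of $\mathbb F_p[\beta K]$, the diagonal block is unitriangular. The ordering is first by total $u$-degree and then by exponent sequence. ∎

**Proof of Theorem A.** The ring $\mathcal P_N$ is a domain. So Proposition 5.2 implies that the elements $(\pi i)^jG^{\mathfrak m}(\mathbf a)$ are linearly independent. They are counted by $H(t)$, so by (M1) they form a basis. Thus the map $\mathcal Z_N\to\mathcal P_N$ of Proposition 2.1 is surjective. By Proposition 4.6 it is also injective. ∎

## 6. Proof of Theorem B

Take $N=6$. In this section $m$ and $n$ denote nonnegative integers with $m+n=w-2$. For even $a$ with $0\le a\le w-3$, put
$$J_a=G^{\mathfrak m}(0^a,\rho,0^{w-2-a},1)-G^{\mathfrak m}(0^a,\bar\rho,0^{w-2-a},1),\qquad J=\sum_aC_aJ_a .$$
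The period of $J$ is $2i$ times the sum in Theorem B.

**The action of $\mathfrak u$.** Let $\sigma$ be a generator of $\mathfrak u$ of degree $m+1<w$, with depth-one part $\sum f_\varepsilon\operatorname{ad}(e_0)^me_\varepsilon$. Put $\gamma_\varepsilon=G^{\mathfrak m}(0^n,\varepsilon)$. By (M2),
$$\sum_{a+b=w-2}\sigma G^{\mathfrak m}(0^a,\rho,0^b,1)\,X^aY^b=f_\rho\gamma_1(X-Y)^m(Y^n-X^n)+f_{\bar\rho}\gamma_\rho X^nY^m .$$
Subtract the same formula with $\rho$ and $\bar\rho$ exchanged, and use $f_{\bar\rho}=(-1)^mf_\rho$.

If $m$ is even, only a multiple of $X^nY^m$ remains, and $n$ is odd. So $\sigma J=0$.

If $m$ is odd, use the distribution relations in the form
$$\gamma_\rho+\gamma_{\bar\rho}=2c_n\gamma_1,\qquad c_n=\tfrac12(1-2^{-n})(1-3^{-n}).$$
They give $\sigma J=2f_\rho\gamma_1L_n$, where
$$L_n=\sum_a\left(\binom m{a-n}-\binom ma\right)C_a-c_nC_n .$$
We have $L_0=0$. The equations $L_n=0$ for $n=2,4,\dots,w-3$ are the sum rules that Panzer found to be necessary (see [B]).

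**Solving the equations.** For these $n$, the number $c_n$ has negative $3$-adic valuation, because $2^n-1<3^n$. Divide the equation $L_n=0$ by $-c_n$. The matrix of the system in the unknowns $C_2,\dots,C_{w-3}$ is then the identity modulo $3$.

So the solution space is one-dimensional. The solution with $C_0=1$ has $C_n\in3\mathbb Z_{(3)}$ for $n\ge2$. Substituting back gives $c_nC_n\equiv-1\pmod3$. Hence every $C_n$ is nonzero. Clearing denominators gives integers.

**Existence.** For this solution, $J$ is killed by all generators of degree less than $w$. By (M1), the weight-$w$ elements with this property form a two-dimensional space. It is spanned by $G^{\mathfrak m}(0^{w-1},1)$ and $(\pi i)^w$. The period of the first is real and nonzero, while the periods of $J$ and $(\pi i)^w$ are purely imaginary. Hence $J\in\mathbb Q(\pi i)^w$.

**Uniqueness.** Suppose that some combination $J$ reduces to products and depth-one values. Then it is killed by every bracket $[\sigma,\sigma']$ of degree $w$.

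Take generators $\sigma$ of even degree $m+1$ and $\sigma'$ of odd degree $n+1\ge3$. Since $\sigma'J=0$, we get
$$0=\sigma'\sigma J=2f_\rho\,\sigma'(\gamma_1)\,L_n .$$
By (M3), both $f_\rho$ and $\sigma'(\gamma_1)$ are nonzero. So all $L_n$ vanish, and $(C_a)$ is proportional to the solution above. ∎

For $w=5$ and $w=7$ the solutions are $(C_0,C_2)=(2,3)$ and $(C_0,C_2,C_4)=(29,57,54)$. These agree with the identities in [SZ, §4.2].
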